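\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Gs}{\mathcal{G}^s}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newenvironment{proof}{\medskip\noindent{\em Proof:}}{\hfill$\Box$\medskip}

\title{Propagation of Gevrey singularities\\ at a Gevrey boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract}: We prove that Gevrey singularities of order $s\geq 3$ for second order boundary value problems travel along the generalized bicharacteristics of Melrose and Sj\"ostrand, assuming only that the boundary and the coefficients are Gevrey of the same order. In particular, Lebeau's theorem on the non-diffraction of Gevrey 3 singularities holds outside a Gevrey 3 obstacle. This answers a question recorded by Hitrik, Lascar, Sj\"ostrand, and Zerzeri. As a consequence, the cubic resonance-free region of Bardos, Lebeau, and Rauch extends from analytic to Gevrey 3 non-trapping obstacles. The proof combines exponential weights with an almost holomorphic deformation of the normal variable.

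\tableofcontents

\section{Introduction and statement of results}

A ray grazing a convex obstacle carries the $C^\infty$ singularities of a wave past the obstacle, while analytic singularities may also creep along the boundary into the shadow. The general propagation theorems are due to Melrose and Sj\"ostrand \cite{MS} in the first case and to Sj\"ostrand \cite{Sj80} in the second. Lebeau \cite{Le} located the transition: when the boundary and the coefficients are analytic, Gevrey singularities of order $s\geq3$ behave like the smooth ones, and those of order $s<3$ like the analytic ones. Diffraction by Gevrey boundaries was then studied by B.~Lascar and R.~Lascar \cite{LL91}, \cite{LL97}. In their work on semiclassical Gevrey operators, Hitrik, Lascar, Sj\"ostrand, and Zerzeri \cite{HLSZ1} list as open the validity of Lebeau's theorem for an obstacle which is only of Gevrey class 3. We shall prove that it is valid, and more generally that the Melrose--Sj\"ostrand theorem holds in every Gevrey class of order $s\geq 3$, with no loss in the index and no condition on the order of tangency of the rays.

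\bigskip\noindent
Let $s>1$. A smooth function $a$ is of class $\Gs$ if $|\partial^\alpha a|\leq C^{1+|\alpha|}(\alpha!)^s$ for all $\alpha$, locally. We write $\Gs_b$ when the bounds are global and $\Gs_0$ when the support is compact. Let $X$ be a closed domain with $\Gs$ boundary in a $\Gs$ manifold of dimension $d+1\geq2$. Let $P$ be a second order differential operator with $\Gs$ coefficients near $X$ and real principal symbol $p$, such that $\partial X$ is non-characteristic. Near a boundary point, after changing the sign of $P$ if necessary, there are {\it normal coordinates} $(x,y)\in\R\times\R^d$ in which $X=\{x\geq0\}$ and
\begin{equation}\label{normal}
p=\xi^2-r(x,\rho),\qquad H_p=2\xi\partial_x+(\partial_xr)\partial_\xi-H_r,\qquad \rho=(y,\eta).
\end{equation}
Here $H_r=r'_\eta\cdot\partial_y-r'_y\cdot\partial_\eta$. These coordinates are unique up to maps $(x,y)\mapsto(x,\kappa(y))$. They are of class $\Gs$, since their construction \cite[Appendix C.5]{Ho} uses only ordinary differential equations and the inverse function theorem, see \cite{Ko}. The boundary operator will be
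$$
\mathcal Bu=u|_{\partial X}\qquad\text{or}\qquad \mathcal Bu=(\partial_xu+qu)|_{\partial X},\quad q\in\Gs(\partial X;\C).
$$

\medskip\noindent
For the applications we let $u$ depend on a parameter $h$, which varies in a subset of $(0,1]$ accumulating at $0$. A quantity is {\it negligible} if it is $\Oo(\exp(-ch^{-1/s}))$ for some $c>0$, and {\it moderate} if it is $\Oo(\exp(ch^{-1/s}))$ for every $c>0$. A family $u$ of distributions is {\it admissible} if, locally and for some $N$, it is moderate in $H^{-N}$ in the interior $X^\circ$, and moderate in $H^2((0,\delta);H^{-N}(\R^d))$ at the boundary. By partial hypoellipticity \cite[Theorem B.2.9]{Ho}, this includes every extendible distribution $u$, independent of $h$, with $Pu\in C^\infty(X)$.

We call $u$ {\it regular} at $(z_0,\zeta_0)\in T^*X^\circ$ if $\beta(hD)\phi u$ is negligible in $L^2$ for some $\phi,\beta\in\Gs_0$ equal to $1$ near $z_0$ and $\zeta_0$, respectively. We call $u$ regular at $(y_0,\eta_0)\in T^*\partial X$ if $\beta(hD_y)\phi(y)u$ is negligible in $L^2((0,\delta)\times\R^d)$ for some $\delta>0$ and some $\phi,\beta\in\Gs_0$ equal to $1$ near $y_0$ and $\eta_0$. The other points are {\it singular}, and those outside the zero sections form the set
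$$
\WF^s_b(u)\subset (T^*X^\circ\setminus0)\cup(T^*\partial X\setminus0).
$$
When $u$ is independent of $h$, its interior part is the usual Gevrey wave front set $\WF^s(u)$. The singular set of the data is
$$
\mathcal F=\WF^s_b(Pu)\cup\WF^s(\mathcal Bu).
$$

\medskip\noindent
Put $r_0=r(0,\cdot)$. A point of $T^*\partial X\setminus0$ is {\it hyperbolic} if $r_0>0$, {\it glancing} if $r_0=0$, and {\it diffractive} if $r_0=0$ and $\partial_xr>0$. Let $\Sigma_b$ be the quotient of $p^{-1}(0)\subset T^*X\setminus0$ in which the points $x=0$, $\xi=\pm r_0(\rho)^{1/2}$ above $\rho$ are both identified with $\rho$. Our first result, with $s=3$, answers the question above.

\begin{theo}\label{thm1}
Let $s\geq3$, let $u$ be admissible, and let $\rho_0\notin\mathcal F$ be diffractive. Let $\gamma$ be the integral curve of $H_p$ in $p^{-1}(0)$ with $\gamma(0)=\rho_0$. Then for $t_0>0$ small enough, the arc $\gamma([-t_0,t_0])$ is either contained in $\WF^s_b(u)$ or disjoint from it.
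\end{theo}

\noindent
Following \cite{Sj80}, a {\it ray} is a continuous curve $\gamma$ in $\Sigma_b$ with the following properties.
\begin{itemize}
\item[(i)] In $T^*X^\circ$ it is an integral curve of $H_p$.
\item[(ii)] If $\gamma(t_0)$ is hyperbolic, then $\gamma(t)\in T^*X^\circ$ for $t\neq t_0$ close to $t_0$.
\item[(iii)] If $\gamma(t_0)$ is glancing, then $(x(t),\rho(t))$ has the derivative $(0,-H_{r_0})$ at $t_0$.
\end{itemize}
A ray is a {\it generalized bicharacteristic} if it is also an integral curve of $H_p$ near each time at which it is diffractive. This agrees with \cite{MS}, \cite[Definition 24.3.7]{Ho}, see the remark in Section \ref{rays}.

\begin{theo}\label{thm2}
Let $s>1$ and let $u$ be admissible. Then $\WF_b^s(u)\setminus\mathcal F$ is contained in $\Sigma_b$ and is a union of rays, maximally extended in $\Sigma_b\setminus\mathcal F$. If $s\geq3$, it is a union of generalized bicharacteristics, maximally extended in $\Sigma_b\setminus\mathcal F$.
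\end{theo}

\noindent
Let now $\Omega\subset\R^n$, $n\geq2$, be the connected exterior of a compact obstacle with $\Gs$ boundary. The generalized bicharacteristics of $\partial_t^2-\Delta$ on $\R\times\overline\Omega$ project to unit speed curves in $\overline\Omega$, the {\it generalized geodesics}. The obstacle is {\it non-trapping} if for each ball there is a bound on the time during which a generalized geodesic can stay in it. Let $R(\lambda)=(-\Delta-\lambda^2)^{-1}$ be the Dirichlet or Neumann resolvent, continued meromorphically from $\Im\lambda>0$ to $\Re\lambda>0$. Its poles are the resonances.

\begin{theo}\label{thm3}
Let $s\geq3$ and let the obstacle be non-trapping, with $\Gs$ boundary.
\begin{itemize}
\item[(a)] For each $\chi\in C_0^\infty(\R^n)$ there are $c,C,T>0$ such that the region $\Re\lambda\geq C$, $-c(\Re\lambda)^{1/s}\leq\Im\lambda\leq0$ contains no resonances, and in this region
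$$
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\leq C|\lambda|^{-1}e^{T|\Im\lambda|}.
$$
\item[(b)] Let $v$ be the total field produced by the incident wave $e^{ikx\cdot\omega}$, where $k\geq1$, $|\omega|=1$. If $x_0\in\overline\Omega$ lies on no generalized geodesic arriving from infinity with direction $\omega$, then $|v|\leq C\exp(-ck^{1/s})$ near $x_0$, for some $c,C>0$.
\end{itemize}
\end{theo}

\noindent
For analytic obstacles, the cubic resonance-free region is due to Bardos, Lebeau, and Rauch \cite{BLR}. For smooth strictly convex obstacles it is due to Harg\'e and Lebeau \cite{HL}, see also \cite{SZ95}. For general smooth non-trapping obstacles, \cite{MS} gives logarithmic regions, see \cite[Section 4.6]{DZ}.

\medskip\noindent
{\it Remark}. The condition $s\geq3$ is sharp. The ball has a sequence of resonances with $\Im\lambda\sim-c(\Re\lambda)^{1/3}$, so Theorem \ref{thm3}(a) fails for every $s<3$. The resonance-free region will be deduced from Theorem \ref{thm1}, by way of the second part of Theorem \ref{thm2}, with no further use of $s\geq3$. These two statements therefore fail for $s<3$ as well.

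\bigskip\noindent
The index 3 enters the proof as follows. Gevrey regularity allows us to move the normal variable to a contour $x+i\theta(x)$ with $0\leq\theta\leq\mu$, where $\mu$ is a small multiple of $h^{1-1/s}$. To keep the boundary condition we need $\theta(0)=0$. To first order in $\theta$, the symbol $p$ acquires the imaginary part $-(2\theta'\xi^2+\theta\,\partial_xr)$. If $\theta$ climbs to the height $\mu$ over a distance comparable to $h^{2/3}$, the uncertainty principle bounds the corresponding operator above by $-\mu/C$. This leaves room for a tangential exponential weight, which localizes the estimate. The slope of the contour is bounded exactly when $s\geq3$. Two points need care. The solution has to be extended to complex $x$, although the equation holds only microlocally. Moreover, the tangential weight has to absorb the exponential growth of this extension while varying slowly along the flow.

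\medskip\noindent
Several ingredients come from earlier work. Complex scaling up to the boundary was introduced for strictly convex obstacles in \cite{HL} and developed in \cite{SZ95}. It was combined with Gevrey deformations in \cite{LL97}, to locate the resonances of convex obstacles of class $s<3$. Weights of size $h^{1-1/s}$ appear in \cite{Ro}, \cite{HLSZ1}, \cite{Xi}. We realize them as exponentials of bounded operators, as is done in the smooth case in \cite{SZ07}, and we estimate them using the decomposition into phase space translations of \cite[Section 3]{HLSZ2}. Deriving propagation from the normals to the wave front set is familiar from the analytic theory \cite{Sj82}. The approximation of rays is modelled on \cite{MS} and \cite[Section 24.3]{Ho}.

\medskip\noindent
Section \ref{calc} sets up the exponential weights. Section \ref{real} contains the estimates in the real domain, valid for all $s>1$. In Section \ref{deform} we deform the normal variable and prove Theorem \ref{thm1}. Theorems \ref{thm2} and \ref{thm3} are proved in Sections \ref{rays} and \ref{scat}.

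\section{Gevrey operators and exponential weights}\label{calc}

\subsection{Supports and wave front sets}

We write $a^w=a^w(y,hD_y)$ for the Weyl quantization on $\R^d$. We use freely the smooth calculus \cite{Zw}, in particular the sharp G\aa rding inequality and the bound $\|a^w\|\leq\sup|a|+o(1)$. From the Gevrey theory we need the following three facts, each uniform on bounded sets of symbols.
\begin{itemize}
\item[(G1)] If $a,b\in\Gs_b(\R^{2d})$ and $\delta>0$, then $a^wb^w-c^w$ is negligible on $L^2$ for a symbol $c$ which is bounded in $\Gs_b$ and supported within distance $\delta$ of both $\supp a$ and $\supp b$. See \cite{La}, or \cite[Proposition 3.8]{HLSZ1} and the discussion following it. The size of the cutoff there is adjusted by a dilation.
\item[(G2)] If $a\in\Gs_0$, then $|\widehat a(\ell)|\leq C\exp(-c|\ell|^{1/s})$. Moreover, $a$ has an extension $\widetilde a\in\Gs_0$ to the complex domain such that $\overline\partial\widetilde a$ and each of its derivatives are $\Oo(\exp(-c|\Im z|^{-1/(s-1)}))$. See \cite[Section 2]{HLSZ1}.
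\item[(G3)] If $a\in\Gs_0$ and $f\in\Gs$ is real with $|f'|\geq1/C$ on $\supp a$, then $\int e^{if/h}a\,dy$ is negligible. See \cite{LL97}, \cite[Lemma 2.1]{CL}.
\end{itemize}

\begin{lemma}\label{supports}
Let $a_1,\ldots,a_k\in\Gs_b(\R^{2d})$, and assume that for some $\delta>0$ the $\delta$-neighborhoods of their supports have no common point. Then $a_1^w\cdots a_k^w$ is negligible on $L^2$. If one of the symbols vanishes for large $|\eta|$, the product is negligible from $H^{-N}$ to $H^N$, for every $N$.
\end{lemma}

\begin{proof}
The first statement follows by iterating (G1). In the second case the product is polynomially bounded in $1/h$ from $H^{-2N}$ to $H^{2N}$, and we interpolate.
\end{proof}

Let $u$ be moderate in $H^{-N}(\R^d)$, possibly with values in a Hilbert space. Apply the lemma to the identities
$$
\chi^w=\chi^w\beta\phi+\chi^w(1-\beta)\phi+\chi^w(1-\phi),\qquad \beta\phi=\beta\phi\chi^w+\beta\phi(1-\chi)^w,
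$$
where $\beta=\beta(hD)$. We find that $u$ is regular at $\rho_0$ if and only if $\chi^wu$ is negligible for some $\chi\in\Gs_0$ equal to $1$ near $\rho_0$. By a partition of unity, $\chi^wu$ is negligible for every $\chi\in\Gs_0$ supported in the regular set. The lemma also shows that for $a\in\Gs_b$, the family $a^wu$ is regular outside $\supp a$ and wherever $u$ is regular. The same applies to $a^w(hD)^\alpha u$. Thus differential operators with $\Gs$ coefficients preserve regularity, and their symbols may be cut off away from the point under study.

Regularity is invariant under a $\Gs$ change of variables $\kappa$. Indeed, the frequencies $\eta'$ at which $u$ is not controlled contribute to the localized Fourier transform of $u\circ\kappa$ through integrals $\int e^{i(\kappa(y)\cdot\eta'-y\cdot\eta)/h}\phi(y)\,dy$. The gradient of the phase is at least $\langle\eta'\rangle/C$, so (G3) applies with $h/\langle\eta'\rangle$ in place of $h$.

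Let $I$ be a compact interval and let $f$ be moderate in $L^2(I;H^{-N}(\R^d))$. We define the closed set $\T(f)\subset I\times\R^{2d}$ as follows: $(x_1,\rho_1)\notin\T(f)$ if $f$ is regular at $\rho_1$ as a family with values in $L^2(J)$, for some neighborhood $J$ of $x_1$ in $I$. The boundary part of $\WF_b^s(u)$ is the part of $\T(u)$ where $x=0$, $\eta\neq0$. In particular it does not depend on the choice of normal coordinates.

\subsection{Conjugation by exponential weights}

Throughout the paper,
\begin{equation}
\tau=\varepsilon h^{-1/s},\qquad \mu=h\tau=\varepsilon h^{1-1/s},\qquad 0<\varepsilon\leq1.
\end{equation}
{\it In every argument the symbols and cutoffs are chosen first. Then $\varepsilon$ is fixed small enough, and finally $h\to0$.} Thus $h+\mu^2=o(\mu)$, and moderate quantities are bounded by $e^{o(\tau)}$. A negligible quantity whose rate is independent of $\varepsilon$ is $\Oo(e^{-M\tau})$, for any $M$ given in advance.

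Let $\mathcal A=\C+\Gs_0(\R^{2d})$, and let $G\in\mathcal A$ be real. Then $G^w$ is bounded and selfadjoint.

\begin{prop}\label{conj}
Uniformly for $a$ in a bounded subset of $\mathcal A$, we have in $\mathcal L(L^2)$,
$$
e^{\tau G^w}a^we^{-\tau G^w}=a^w+i\mu(H_aG)^w+\Oo(\mu^2).
$$
\end{prop}

\begin{proof}
We may subtract the constants from $a$ and $G$. The operators $T_\ell=(e^{i\ell\cdot\rho})^w$ are unitary, and $[T_\ell,T_{\ell'}]$ is a multiple of $T_{\ell+\ell'}$, with a coefficient of modulus at most $h|\ell||\ell'|$. Fourier inversion gives
$$
\|\mathrm{ad}^k_{G^w}a^w\|\leq h^k\int(|\ell_0|+\dots+|\ell_k|)^k\,|\widehat a(\ell_0)|\prod_{j=1}^k|\ell_j||\widehat G(\ell_j)|\,d\ell_0\cdots d\ell_k.
$$
For every $c>0$ we have $t^k\leq(s/c)^{sk}k!^s\exp(ct^{1/s})$, and $t^{1/s}$ is subadditive. Taking $c$ small and using (G2), we get
$$
\|\mathrm{ad}^k_{G^w}a^w\|\leq C^{k+1}h^kk!^s.
$$
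Expand $e^{\tau G^w}a^we^{-\tau G^w}$ by Taylor's formula in $\tau$, to the order $N=[h^{-1/s}]$. The $k$th term is bounded by $C(C\mu)^kk!^{s-1}$. For $k\leq N$ the ratio of two consecutive bounds is at most $C\mu N^{s-1}\leq C\varepsilon\leq1/e$. Hence the terms with $2\leq k<N$ add up to $\Oo(\mu^2)$, and the remainder is $\Oo(e^{-N+2\tau\|G^w\|})$, which is negligible. Finally, $\tau[G^w,a^w]=i\mu(H_aG)^w+\Oo(\mu h^2)$.
\end{proof}

\begin{lemma}\label{local}
Let $a,b\in\mathcal A$ and $m\in\R$.
\begin{itemize}
\item[(i)] If $\supp a\cap\supp b=\emptyset$, then $a^we^{tG^w}b^w$ is negligible for $|t|\leq\tau$, with a rate independent of $\varepsilon$.
\item[(ii)] If $G<m$ on $\supp b$, then $e^{\tau G^w}b^w$ and $b^we^{\tau G^w}$ are $\Oo(e^{m\tau})$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Take a real $F\in\mathcal A$ equal to $1$ near $\supp a$ and to $0$ near $\supp b$. Let $\tau'=\varepsilon'h^{-1/s}$, with $\varepsilon'$ small and fixed. By Lemma \ref{supports},
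$$
e^{\tau'F^w}b^w=b^w+\int_0^{\tau'}e^{tF^w}F^wb^w\,dt=\Oo(1),
$$
and similarly $a^we^{\tau'(1-F^w)}=\Oo(1)$. By Proposition \ref{conj}, $K=e^{\tau'F^w}G^we^{-\tau'F^w}$ is uniformly bounded. Therefore
$$
a^we^{tG^w}b^w=e^{-\tau'}\big(a^we^{\tau'(1-F^w)}\big)\,e^{tK}\,\big(e^{\tau'F^w}b^w\big)=\Oo(e^{-\tau'+C\tau}).
$$

(ii) Take $G_1\in\mathcal A$ with $G_1\leq m$ everywhere and $G_1=G$ near $\supp b$. The sharp G\aa rding inequality gives $e^{\tau G_1^w}=\Oo(e^{m\tau})$. The difference
$$
e^{\tau G^w}b^w-e^{\tau G_1^w}b^w=\int_0^\tau e^{(\tau-t)G_1^w}(G-G_1)^we^{tG^w}b^w\,dt
$$
is negligible by (i). The other bound follows by taking adjoints.
\end{proof}

\begin{lemma}\label{test}
Let $f$ be moderate in $L^2(I\times\R^d)$, with $(1-\chi)^wf$ negligible for some $\chi\in\Gs_0(\R^{2d})$. Let $g=\varphi(x)+G(\rho)$, with $\varphi$ real and continuous.
\begin{itemize}
\item[(i)] If $g<m$ on $\T(f)$, then $e^{\tau g^w}f=\Oo(e^{m\tau})$.
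\item[(ii)] If $g>m$ at some point of $\T(f)$, then this estimate fails.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The set $\T(f)$ is compact, so $g<m'$ on it for some $m'<m$. Given $x_1\in I$, we can write $\chi=\chi_1+\chi_2$, where $\chi_1^wf$ is negligible for $x$ near $x_1$ and $g(x_1,\cdot)<m'$ on $\supp\chi_2$. Lemma \ref{local}(ii) gives the estimate near $x_1$, and we cover $I$ by finitely many such neighborhoods.

(ii) Suppose that the estimate holds and $g(x_1,\rho_1)>m$. If $\chi_1$ is supported close to $\rho_1$, Lemma \ref{local}(ii) gives $\chi_1^wf=(\chi_1^we^{-\tau g^w})e^{\tau g^w}f=\Oo(e^{-c\tau})$ near $x_1$. Thus $(x_1,\rho_1)\notin\T(f)$.
\end{proof}

\noindent
Taking $f$ independent of $x$, we get the same lemma for the singular set of a family on $\R^d$.

\section{Estimates in the real domain}\label{real}

In this section $s>1$ is arbitrary and $u$ is admissible.

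\subsection{Interior points}

The following is known, see \cite{La}. We give the proof because it will be used again at the boundary.

\begin{prop}\label{interior}
In $T^*X^\circ\setminus\mathcal F$, the set $\WF^s_b(u)$ is contained in $p^{-1}(0)$ and invariant under the flow of $H_p$.
\end{prop}

\begin{proof}
We work in a chart. Let $m$ be a point of this set, and let $g$ be a real quadratic polynomial with $g(m)=0$ and $g<0$ at all other singular points near $m$. We claim that
\begin{equation}\label{claim}
p(m)=H_pg(m)=0.
\end{equation}
Let $\omega>0$, and let $B$ be a small ball around $m$ on which $p$ and $H_pg$ vary by less than $\omega$. Take $\psi\in\Gs_0(B)$ equal to $1$ near $m$, and a real $G\in\mathcal A$ equal to $g$ on $B$. Let $p_h=p+\Oo(h)$ be the Weyl symbol of $h^2P$. We cut off $p$ and $p_h$ outside $B$.

The singular points of $f=p_h^w\psi^wu$ are singular points of $u$ in $\supp\psi\cap\supp(1-\psi)$. There $G<-2c$ for some $c>0$. By Lemma \ref{test}, $e^{\tau G^w}f=\Oo(e^{-2c\tau})$, whereas $v=e^{\tau G^w}\psi^wu$ satisfies $\|v\|\geq e^{-c\tau}$ along a sequence $h\to0$. Along this sequence we divide $v$ by its norm, and Proposition \ref{conj} gives
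$$
\big(p^w+i\mu(H_pG)^w\big)v=o(\mu).
$$
Hence $(p^wv|v)$ and $((H_pG)^wv|v)$ tend to $0$. By Lemma \ref{local}(i), $v=\psi_1^wv+o(1)$ for some $\psi_1\in\Gs_0(B;[0,1])$. It follows that $|p(m)|\leq\omega$ and $|H_pg(m)|\leq\omega$, which proves (\ref{claim}).

The choice $g=-|\cdot-m|^2$ shows that $p(m)=0$ for every $m$. If an open ball with center $m'$ is free of singular points and has $m$ on its boundary, we take $g=|m-m'|^2-|\cdot-m'|^2-|\cdot-m|^2$ and find that $H_p(m)$ is orthogonal to $m'-m$. By Bony's theorem \cite[Theorem 8.5.11]{Ho}, a closed set is invariant under a Lipschitz vector field which is orthogonal to all such exterior normals.
\end{proof}

\subsection{Reduction to a first order system}\label{system}

Fix $\rho_0=(y_0,\eta_0)\in T^*\partial X\setminus0$ outside $\mathcal F$. Subtracting $\mathcal Bu$ or $x\mathcal Bu$ from $u$, we may assume that $\mathcal Bu=0$ near $y_0$. This does not change the singular points of $u$ and $Pu$ with $\rho$ near $\rho_0$. Put $q=0$ in the Dirichlet case. The vector $(u,\,hD_xu-ihqu)$ solves a first order system in $x$ with right hand side $(0,h^2Pu)$. We set
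$$
U=(u_0,u_1)=\psi_0^w\phi_0(y)\,(u,\ hD_xu-ihqu),
$$
where $\phi_0,\psi_0\in\Gs_0$ are equal to $1$ near $y_0$ and $\rho_0$. We also cut off the symbols of the system, including $r$, outside a neighborhood of $\rho_0$.

Let $\mathcal H=L^2(\R^d)$. We use $|\cdot|$ for the norms in $\mathcal H$ and $\mathcal H^2$, and $\|\cdot\|$ for the corresponding $L^2$ norms in $x$. By Lemma \ref{supports}, there are an interval $I=[0,\delta]$ and an open ball $\V\ni\rho_0$, not meeting $\eta=0$, with the following properties. The family $U$ is moderate in $H^1(I;\mathcal H^2)$,
\begin{equation}\label{sys}
hD_xU=A(x)U+F,\qquad A=\begin{pmatrix}0&1\\ r^w&0\end{pmatrix}+hB^w,
\end{equation}
\begin{equation}\label{bc}
u_0(0)=0\quad\text{or}\quad u_1(0)=0,
\end{equation}
and $\chi^wF$ is negligible in $L^2(I;\mathcal H^2)$ for all $\chi\in\Gs_0(\V)$. The matrix $B$ is a polynomial in $h$ with coefficients in $\Gs_0(\R\times\R^{2d})$. We are free to decrease $\delta$ and $\V$, and we arrange that no point of $\mathcal F$ lies over $I\times\V$.

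The inequality $\|f'\|^2\leq C\|f\|\,\|f\|_{H^2}$ on an interval shows that $\T(U)$ and $\T(u)$ have the same intersection with $[0,\delta)\times\V$. We denote it by $\T$.

\begin{prop}\label{tang}
Let $m=(x_1,\rho_1)\in\T$. Let $g=\varphi(x)+g_0(\rho)$ be a real quadratic polynomial with $g(m)=0$ and $g<0$ at all other points of $\T$ near $m$. Then
\begin{equation}\label{cone}
r(m)\geq0,\qquad |H_rg_0(m)|\leq2\,r(m)^{1/2}\,|\varphi'(x_1)|.
\end{equation}
In particular, $r\geq0$ on $\T$.
\end{prop}

\begin{proof}
Let $J\times B_0$ be a small neighborhood of $m$ in $[0,\delta)\times\V$ on which $r$, $H_rg_0$, and $\varphi'$ vary by less than $\omega$. Take cutoffs $\phi(x)$, $\psi(\rho)$ supported in $J$, $B_0$ and equal to $1$ near $x_1$, $\rho_1$. Let $G\in\mathcal A$ be real and equal to $g_0$ on $B_0$, and put
$$
V=(v_0,v_1)=e^{\tau\varphi}e^{\tau G^w}\phi\psi^wU.
$$
We have $g<-2c$ on $\T((hD_x-A)\phi\psi^wU)$, for some $c>0$. As in the previous proof, Lemma \ref{test} gives $\|V\|\geq e^{-c\tau}$ along a sequence, and after dividing $V$ by its norm we obtain in $L^2(I;\mathcal H)$,
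\begin{align*}
hD_xv_0&=v_1-i\mu\varphi'v_0+o(\mu),\\
hD_xv_1&=\big(r^w+i\mu(H_rG)^w\big)v_0-i\mu\varphi'v_1+o(\mu).
\end{align*}
The function $(v_1(x)|v_0(x))_{\mathcal H}$ vanishes at both ends of $I$, by (\ref{bc}) and the choice of $\phi$. Integrating its derivative, we get, with scalar products in $L^2(I;\mathcal H)$,
$$
i(r^wv_0|v_0)-i\|v_1\|^2-\mu((H_rG)^wv_0|v_0)+2\mu(\varphi'v_1|v_0)=o(\mu).
$$
We take the imaginary and real parts, and freeze the symbols at $m$ using Lemma \ref{local}(i). A limit point $(\alpha_0,\alpha_1)$ of $(\|v_0\|,\|v_1\|)$ then satisfies
$$
\alpha_0^2+\alpha_1^2=1,\qquad|\alpha_1^2-r(m)\alpha_0^2|\leq\omega,\qquad |H_rg_0(m)|\,\alpha_0^2\leq2|\varphi'(x_1)|\alpha_0\alpha_1+3\omega.
$$
By compactness these relations also have a solution with $\omega=0$. Then $\alpha_0\neq0$, and (\ref{cone}) follows. For the last statement, take $g=-|\cdot-m|^2$.
\end{proof}

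\subsection{Normal frequencies}

We shall use the following two observations several times. First, for a function $Y\in H^1(\R)$ with values in a Hilbert space,
\begin{equation}\label{lowfreq}
\|hD_xY\|\leq a\|Y\|+e\quad\Longrightarrow\quad\|Y\|\leq2\,\|1_{[-2a,2a]}(hD_x)Y\|+e/a.
\end{equation}
Indeed, the remaining frequencies contribute at most $\|hD_xY\|/(2a)$.

Second, let $0<x_0<\delta$, let $K\subset\R$ be compact, and let $\chi\in\Gs_0(\V)$. Suppose that $u$ is regular at $(x_0,\xi,\rho)$ for all $\xi\in K$, $\rho\in\supp\chi$. If $\phi\in\Gs_0(\R)$ is supported close enough to $x_0$, then for every $L>0$,
\begin{equation}\label{gauss}
1_K(hD_x)\,\Phi\phi\chi^wU\ \text{ is negligible},\qquad\Phi(x)=e^{-L\tau(x-x_0)^2},
\end{equation}
with a rate independent of $\varepsilon$. To see this, take $\beta\in\Gs_0$ equal to $1$ near $K$ and supported close to $K$. Then $\beta(hD_x)\phi\chi^wU$ is negligible, by Lemma \ref{supports} in $\R^{1+d}$. On the other hand, $1_K(hD_x)\Phi(1-\beta(hD_x))=\Oo(e^{-c/(h^2\tau)})$, since the Fourier transform of $\Phi$ is a Gaussian.

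\begin{lemma}\label{proj}
Let $0<x_0<\delta$ and $\rho_1\in\V$. Then $(x_0,\rho_1)\in\T$ if and only if $u$ is singular at $(x_0,\xi,\rho_1)$ for some $\xi\in\R$.
\end{lemma}

\begin{proof}
If $(x_0,\rho_1)\notin\T$, then $u$ is regular at all these points, directly from the definitions. Conversely, assume that they are all regular. Let $a=1+\sup_{x,h}\|A(x)\|$. Choose $\phi$ and $\chi$, equal to $1$ near $x_0$ and $\rho_1$, so that (\ref{gauss}) holds with $K=[-2a,2a]$. Take $G\in\mathcal A$ with $G\leq0$, $G(\rho_1)=0$, and $G=-2$ on $\supp(1-\chi)$. Take $L$ with $L(x-x_0)^2\geq2$ on $\supp(1-\phi)$.

The weight $G-L(x-x_0)^2$ is at most $-2$ on $\T((hD_x-A)\phi\chi^wU)$. By Proposition \ref{conj} and Lemma \ref{test}(i), the function $Y=e^{\tau G^w}\Phi\phi\chi^wU$ satisfies $\|hD_xY\|\leq a\|Y\|+\Oo(e^{-\tau})$. Now (\ref{lowfreq}) and (\ref{gauss}) give $Y=\Oo(e^{-\tau})$, and Lemma \ref{test}(ii) shows that $(x_0,\rho_1)\notin\T$.
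\end{proof}

\section{Complex deformations of the normal variable}\label{deform}

We keep the notation of Subsection \ref{system}, with $\rho_0$ hyperbolic or diffractive. Let $\gamma$ be the integral curve of $H_p$ through the point $x=0$, $\xi=-r_0(\rho_0)^{1/2}$, $\rho=\rho_0$. For small $t_0>0$, the {\it incoming half-ray} $\gamma([-t_0,0))$ lies in $x>0$. The outgoing half-ray is defined in the same way, with the opposite signs of $\xi$ and $t$. By Proposition \ref{interior}, each half-ray is either entirely regular or entirely singular.

{\it We assume that the incoming half-ray is regular}, and we want to show that $(0,\rho_0)\notin\T$. After decreasing $\delta$ and $\V$, we have
\begin{equation}\label{out}
u\text{ is regular at }(x,\xi,\rho)\text{ if }\ 0<x<\delta,\ \rho\in\V,\ r(x,\rho)>0,\ \xi<r(x,\rho)^{1/2}.
\end{equation}
Indeed, only $\xi=-r^{1/2}$ needs to be considered. Along the backward trajectory from such a point, $\xi$ stays negative during the time $t_0$. This follows from continuity in the hyperbolic case, and from $\dot\xi=\partial_xr>0$ in the diffractive case. The trajectory therefore stays in $x>0$, and it ends close to the regular point $\gamma(-t_0)$.

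\subsection{Almost holomorphic extensions of outgoing solutions}\label{ext}

The construction depends on the following data, which will be specified later. Let $\chi,\psi\in\Gs_0(\V;[0,1])$, with $\chi=1$ near $\rho_0$ and $\psi=1$ near $\supp\chi$. Put
$$
r^\sharp=\psi r+(1-\psi)\qquad\text{or}\qquad r^\sharp=\psi r+(1-\psi)x,
$$
in the hyperbolic and the diffractive case, respectively. Let $0<x_0<\delta/2$ and $0<b<a$ satisfy
\begin{equation}\label{ab}
|r^\sharp|\leq a^2/4\ \text{ on }[0,2x_0]\times\R^{2d},\qquad r(x_0,\cdot)>b^2\ \text{ on }\supp\psi.
\end{equation}
Let $A^\sharp$ be obtained from $A$ by replacing $r$ with $r^\sharp$, and set
$$
G=6a(\chi-1),\qquad W=e^{\tau G^w}U.
$$
Since $G\leq0$, the family $W$ is moderate. We extend the symbol of $A^\sharp$ almost holomorphically in $x$ by (G2), the term $(1-\psi)x$ being extended holomorphically, and we put
$$
\mathbf A(z)=e^{\tau G^w}A^\sharp(z)e^{-\tau G^w},\qquad z=x+it,\quad0\leq x\leq2x_0,\quad0\leq t\leq\mu.
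$$
As $\mu^{-1/(s-1)}\geq h^{-1/s}$, the operator $\partial_{\bar z}\mathbf A$ is negligible, with a rate independent of $\varepsilon$. Since $H_{r^\sharp}G=H_rG$, Taylor's formula and Proposition \ref{conj} give
\begin{equation}\label{Az}
\mathbf A(x+it)=\begin{pmatrix}0&1\\R+iQ&0\end{pmatrix}+o(\mu),\qquad R=(r^\sharp)^w,\quad Q=(t\,\partial_xr^\sharp+\mu H_rG)^w.
\end{equation}
The symbols of $R$ and $Q$ are evaluated at the real point $x$, so these operators are selfadjoint. In this subsection we give $\mathcal H^2$ the equivalent norm $((a/2)^2|w_0|^2+|w_1|^2)^{1/2}$. By (\ref{ab}), the norm of $\mathbf A$ is then at most $a/2+o(1)$.

On the real axis,
\begin{equation}\label{Weq}
(hD_x-\mathbf A)W=e^{\tau G^w}\big(F+(A-A^\sharp)U\big)=\Oo(e^{-5a\tau})\quad\text{in }L^2.
\end{equation}
To check this, take $\chi_1\in\Gs_0(\V)$ with $\chi_1=1$ near $\supp\chi$ and $\psi=1$ near $\supp\chi_1$. Then $\chi_1^w(F+(A-A^\sharp)U)$ is negligible. Also $G=-6a$ on $\supp(1-\chi_1)$, so Lemma \ref{local}(ii) applies to the rest.

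\medskip\noindent
We extend $W$ by solving the system in the imaginary direction:
\begin{equation}\label{extW}
h\partial_t\mathbf W(x,t)=-\mathbf A(x+it)\mathbf W(x,t),\qquad\mathbf W(x,0)=W(x).
\end{equation}
This requires no information on the derivatives of $F$. The solution is $H^1$ in $x$, and $|\mathbf W(x,t)|\leq e^{a\tau}|W(x)|$. Integrating backward, with $a$ replaced by any fixed $\alpha>0$ in the definition of the norm, we also get
\begin{equation}\label{back}
|W(x)|\leq C_\alpha e^{\alpha t/h}|\mathbf W(x,t)|\qquad\text{if }\ \sup_\rho|r^\sharp(x,\rho)|\leq\alpha^2/4.
\end{equation}
The error $Z=(hD_x-\mathbf A)\mathbf W$ satisfies
$$
h\partial_tZ=-\mathbf AZ+2ih(\partial_{\bar z}\mathbf A)\mathbf W.
$$
By (\ref{Weq}) and Duhamel's formula,
\begin{equation}\label{Z}
\big\|\sup_{0\leq t\leq\mu}|Z(\cdot,t)|\,\big\|_{L^2(0,2x_0)}=\Oo(e^{-4a\tau}).
\end{equation}

Outgoing waves decay in the upper half-plane, and the next lemma shows that this holds for our extension.

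\begin{lemma}\label{decay}
We have $|\mathbf W(x_0,\mu)|\leq e^{-b\tau+o(\tau)}$.
\end{lemma}

\begin{proof}
By (\ref{out}) and (\ref{ab}), we can choose $\phi\in\Gs_0((0,2x_0))$, equal to $1$ near $x_0$, so that (\ref{gauss}) holds with $K=[-2a,b]$ and with $\psi$ in place of $\chi$. Take $L$ with $L(x-x_0)^2\geq5a$ on $\supp\phi'$, and put
$$
Y(t)=Y(x,t)=\phi(x)\Phi(x+it)\mathbf W(x,t).
$$
Notice that $|\Phi(x+it)|=\Phi(x)e^{L\tau t^2}$ and $\tau t^2=o(\tau)$. We have
$$
hD_xY=\big(\mathbf A+2iL\mu(z-x_0)\big)Y+E,\qquad(h\partial_t+hD_x)Y=E,
$$
where $E=\phi\Phi Z+(hD_x\phi)\Phi\mathbf W$. By (\ref{Z}) and the choice of $L$, $\|E(t)\|\leq e^{-4a\tau+o(\tau)}$. The first equation gives
\begin{equation}\label{DY}
\|hD_xY(\mu)\|\leq a\|Y(\mu)\|+\|E(\mu)\|.
\end{equation}
With $\Pi=1_{[-2a,2a]}(hD_x)$, the second one gives
$$
\Pi Y(\mu)=e^{-\tau hD_x}\Pi Y(0)+\frac1h\int_0^\mu e^{-(\mu-t)D_x}\Pi E(t)\,dt.
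$$
Splitting the first term at the frequency $b$, we obtain
$$
\|\Pi Y(\mu)\|\leq e^{-b\tau}\|Y(0)\|+e^{2a\tau}\|1_{[-2a,b]}(hD_x)Y(0)\|+e^{-2a\tau+o(\tau)}.
$$
By Lemma \ref{local}(ii), $Y(0)=e^{\tau G^w}\Phi\phi\psi^wU+\Oo(e^{-5a\tau})$. Hence the middle term is $\Oo(e^{-3a\tau})$, by (\ref{gauss}). Using (\ref{lowfreq}) and (\ref{DY}), we conclude that $Y(\mu)$ and $hD_xY(\mu)$ are bounded in $L^2$ by $e^{-b\tau+o(\tau)}$. The Sobolev inequality gives the same bound at $x_0$, where $|\Phi(x_0+i\mu)|\geq1$.
\end{proof}

\subsection{The flux along a contour and hyperbolic points}

We return to the standard norm on $\mathcal H^2$, and from now on $\|\cdot\|$ is the $L^2$ norm on $(0,x_0)$. Let $\theta$ be smooth on $[0,x_0]$, with
\begin{equation}\label{theta}
\theta(0)=0,\qquad\theta(x_0)=\mu,\qquad0\leq\theta'\leq1.
\end{equation}
Put $\zeta=1+i\theta'$ and $V(x)=(v_0,v_1)=\mathbf W(x,\theta(x))$. We evaluate $Z$ and $Q$ at $t=\theta(x)$. By (\ref{extW}) we have $hD_xV=\zeta\mathbf AV+Z$, so that (\ref{Az}) gives
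\begin{equation}\label{Veq}
hD_xv_0=\zeta v_1+e_0,\qquad hD_xv_1=\zeta(R+iQ)v_0+e_1,\qquad|e_j|\leq o(\mu)|V|+|Z|.
\end{equation}
The flux $N(x)=(v_1(x)|v_0(x))_{\mathcal H}$ satisfies
\begin{equation}\label{flux}
hN'=i\zeta\big((R+iQ)v_0|v_0\big)-i\bar\zeta\,|v_1|^2+e,\qquad|e|\leq o(\mu)|V|^2+2|Z||V|.
\end{equation}
The weight acts on each component separately, so $N(0)=0$ by (\ref{bc}).

We shall write $\mathcal R$ for any quantity bounded by
$$
o(\mu)\|V\|^2+e^{-2b\tau+o(\tau)}.
$$
Powers of $h$ are of the form $e^{o(\tau)}$. Thus Lemma \ref{decay} and (\ref{Z}) show that $|N(x_0)|$, $\int|e|\,dx$, and $\|e_0\|^2$ are all of the type $\mathcal R$. Our aim is the estimate
\begin{equation}\label{goal}
\mu\|V\|^2\leq\mathcal R,\qquad\text{which implies}\qquad\|V\|\leq e^{-b\tau+o(\tau)}.
\end{equation}

\medskip\noindent
Let $\rho_0$ be hyperbolic. We may assume that $r$ has a positive lower bound on $I\times\V$. Fix $\chi$ and $\psi$, and then $a$ and $b$ with $2b^2\leq r^\sharp\leq a^2/4$ on $I\times\R^{2d}$. Then (\ref{ab}) holds for every $x_0$. Moreover $R\geq b^2$ and $Q\geq-C_0\mu$, with $C_0$ independent of $x_0$. With $\theta=\mu x/x_0$, the real part of (\ref{flux}) reads
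$$
-h\Re N'=\frac{\mu}{x_0}\big((Rv_0|v_0)+|v_1|^2\big)+(Qv_0|v_0)-\Re e.
$$
If $x_0$ is small, the right hand side is at least $\mu|V|^2-|e|$, and an integration gives (\ref{goal}). By (\ref{back}), $|W(x)|\leq Ce^{a\tau x/x_0}|V(x)|$. Hence $W=\Oo(e^{-b\tau/3})$ in $L^2(0,bx_0/(2a))$. Since $G(\rho_0)=0$, Lemma \ref{test}(ii) shows that $(0,\rho_0)\notin\T$.

Complex conjugation of $u$ and of the equation preserves $p$, changes the sign of the singular covectors, and exchanges incoming and outgoing half-rays. We have therefore proved the law of reflection.

\begin{prop}\label{hyp}
Let $s>1$ and let $\rho_0\notin\mathcal F$ be hyperbolic. If one of the two half-rays at $\rho_0$ is regular, then $\rho_0\notin\WF_b^s(u)$.
\end{prop}

\subsection{Diffractive points}

Let now $s\geq3$ and let $\rho_0$ be diffractive. We may assume that $\kappa\leq\partial_xr\leq1/\kappa$ on $I\times\V$, with $0<\kappa\leq1$. We shall choose a large constant $K\geq2$ first, and then a small $x_0$.

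\medskip\noindent
We begin with the weight. Fix $\chi_*,\psi_*\in\Gs_0(\V;[0,1])$, with $\chi_*=1$ near $\rho_0$ and $\psi_*=1$ near $\supp\chi_*$. Fix also $f\in\Gs_0((-2,2);[0,1])$, equal to $1$ on $[-1,1]$. Set
$$
\nu=x_0^{5/4},\quad\chi=\chi_*f\Big(\frac{r_0}{\nu}\Big),\quad\psi=\psi_*f\Big(\frac{r_0}{2\nu}\Big),\quad a=4\Big(\frac{x_0}{\kappa}\Big)^{1/2},\quad b=\Big(\frac{\kappa x_0}{2}\Big)^{1/2}.
$$
On $\supp\psi$ we have $|r_0|\leq4\nu$, and hence $r(x_0,\cdot)\geq\kappa x_0-4\nu$. On all of $I\times\R^{2d}$ we have
\begin{equation}\label{rsharp}
\partial_xr^\sharp\geq\kappa,\qquad|r^\sharp|\leq4\nu+x/\kappa.
\end{equation}
Thus (\ref{ab}) holds when $x_0$ is small. The weight $G=6a(\chi-1)$ is steep in the direction of $r_0$, but $r_0$ is almost conserved: $H_rr_0=H_{r-r_0}r_0=\Oo(x)$. For $0\leq x\leq x_0$ this gives
$$
|H_rG|\leq Ca(1+x_0/\nu)\leq C_0x_0^{1/4},
$$
with $C_0$ independent of $x_0$. By (\ref{Az}) and the sharp G\aa rding inequality,
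\begin{equation}\label{Q}
Q\geq\kappa\theta-C_0x_0^{1/4}\mu-o(\mu).
\end{equation}

\medskip\noindent
Next we choose the contour. With $\ell=h^{2/3}$, let
$$
\theta(x)=\mu\,\frac{1-e^{-x/(K\ell)}}{1-e^{-x_0/(K\ell)}}.
$$
For small $h$,
\begin{equation}\label{slope}
0<\theta'\leq\frac{2\mu}{K\ell}\leq\varepsilon h^{\frac13-\frac1s}\leq1.
\end{equation}
So (\ref{theta}) holds, $1\leq|\zeta|^2\leq2$, and $\mu\leq\ell$. These bounds are the only use of the assumption $s\geq3$.

The operator $R$ has no sign near $x=0$. To eliminate it we use the modified flux $J=\Re(\bar\zeta N)$. From (\ref{flux}),
$$
-hJ'=|\zeta|^2(Qv_0|v_0)+2\theta'|v_1|^2-h\theta''\Im N-\Re(\bar\zeta e).
$$
Since $\theta''=-\theta'/(K\ell)$ and $h^2=\ell^3$,
$$
h|\theta''N|\leq\theta'|v_1|^2+\frac{h^2\theta'}{4K^2\ell^2}|v_0|^2\leq\theta'|v_1|^2+\frac{\mu}{K^3}|v_0|^2.
$$
Integrating over $[0,x_0]$ and using (\ref{Q}), we get
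\begin{equation}\label{energy}
\kappa\int_0^{x_0}\big(\theta|v_0|^2+\theta'|v_1|^2\big)\,dx\leq\big(K^{-3}+2C_0x_0^{1/4}\big)\mu\|v_0\|^2+\mathcal R.
\end{equation}

\medskip\noindent
The left hand side controls $v_0$ even in the boundary layer, where $\theta$ is small. Comparing $v_0(x)$ with $v_0(x+\ell)$, we have
$$
\int_0^\ell|v_0|^2dx\leq2\int_\ell^{2\ell}|v_0|^2dx+2\ell^2\int_0^{2\ell}|v_0'|^2dx.
$$
By (\ref{Veq}), $\ell^2|v_0'|^2=\ell^{-1}|hD_xv_0|^2\leq\ell^{-1}(4|v_1|^2+2|e_0|^2)$. Hence
$$
\|v_0\|^2\leq3\int_\ell^{x_0}|v_0|^2dx+\frac8\ell\int_0^{2\ell}|v_1|^2dx+\frac4\ell\|e_0\|^2.
$$
We have $\theta\geq\mu/(2K)$ for $x\geq\ell$, and $\theta'\geq\mu/(3K\ell)$ for $x\leq2\ell$. Multiplying by $\mu/K$, we obtain
\begin{equation}\label{poincare}
\frac\mu K\|v_0\|^2\leq24\int_0^{x_0}\big(\theta|v_0|^2+\theta'|v_1|^2\big)\,dx+2\|e_0\|^2.
\end{equation}
We now fix $K$, and then $x_0$, so that
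$$
K^{-3}+2C_0x_0^{1/4}\leq\frac{\kappa}{48K},\qquad\frac{5\nu}{\kappa}\leq\frac{b^2}{16}.
$$
Then (\ref{energy}) and (\ref{poincare}) give $\mu\|v_0\|^2\leq\mathcal R$. Integrating the imaginary part of (\ref{flux}), we also get $\|v_1\|^2\leq C\|v_0\|^2+\mathcal R$. This proves (\ref{goal}).

\medskip\noindent
It remains to return to the real axis. For $0\leq x\leq\nu$ we have $|r^\sharp|\leq5\nu/\kappa\leq b^2/16$, by (\ref{rsharp}). Thus (\ref{back}) applies with $\alpha=b/2$, and
$$
\|W\|_{L^2(0,\nu)}\leq Ce^{b\tau/2}\|V\|=\Oo(e^{-b\tau/3}).
$$
By Lemma \ref{test}(ii), $\rho_0\notin\WF_b^s(u)$. By complex conjugation, the same conclusion holds if the outgoing half-ray is regular. Conversely, if $\rho_0$ is regular, then so are all nearby points of $\Sigma_b$, and hence both half-rays. This completes the proof of Theorem \ref{thm1}.

\section{Construction of rays}\label{rays}

Let $S=\WF_b^s(u)\setminus\mathcal F$. By Propositions \ref{interior} and \ref{tang}, $S\subset\Sigma_b$. In the setting of Subsection \ref{system}, put $\pi(x,\xi,\rho)=(x,\rho)$. Lemma \ref{proj} shows that $\pi(S)=\T$ over $[0,\delta)\times\V$. In particular, $S$ is closed in $\Sigma_b\setminus\mathcal F$.

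Let $\mathcal Z$ be the set of all glancing points if $s<3$, and the set of non-diffractive glancing points if $s\geq3$. It is closed. On $\Sigma_b\setminus\mathcal Z$ we have the {\it broken flow}, which follows $H_p$ and is reflected at hyperbolic points. It is a continuous local flow. At a diffractive point this holds because $\xi$ is increasing along nearby trajectories, so that each of them has at most one reflection, with a small jump in $\xi$. By Propositions \ref{interior} and \ref{hyp} and Theorem \ref{thm1}, $S\setminus\mathcal Z$ is invariant under this flow, as long as it stays outside $\mathcal F$. At the points of $\mathcal Z$ we use the following substitute.

\begin{lemma}\label{step}
Let $m_0=(0,\rho_1)\in\T$ be glancing, and let $w=(0,-H_r(m_0))$. Then $\mathrm{dist}(m_0+tw,\T)=\Oo(|t|^{5/4})$ as $t\to0$.
\end{lemma}

\begin{proof}
We treat $t>0$, the other case being the same. Let $c=m_0+tw$, let $D(t)=\Oo(t)$ be its distance to $\T$, and let $m\in\T$ be a nearest point. Then $m-m_0=\Oo(t)$, so $r(m)=\Oo(t)$. Proposition \ref{tang}, with $g=D^2-|\cdot-c|^2-|\cdot-m|^2$, gives
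$$
|(c-m)\cdot(0,H_r(m))|\leq2r(m)^{1/2}D(t).
$$
Hence $(c-m)\cdot w=\Oo(t^{3/2})$. Since $D(t+\sigma)^2\leq|c+\sigma w-m|^2$, the Lipschitz function $D^2$ satisfies $(D^2)'\leq Ct^{3/2}$ almost everywhere.
\end{proof}

\medskip\noindent
Let $m_0\in\pi(S\cap\mathcal Z)$. We construct a ray in $S$ issuing from this point for positive times; negative times are treated in the same way. Let $\mathcal K\subset[0,\delta)\times\V$ be a closed half-ball centered at $m_0$, and let $\mathcal Z_0=\pi(S\cap\mathcal Z)\cap\mathcal K$. Let $C_1=1+\sup_{\mathcal K}(2|r|^{1/2}+|H_r|)$, and take $T>0$ with $C_1T$ smaller than the radius of $\mathcal K$.

Given $0<\omega<1$, consider the $C_1$-Lipschitz curves $c=(x,\rho):[0,T']\to\mathcal K$, with $T'\leq T$ and $c(0)=m_0$, such that
\begin{itemize}
\item[1)] $|\dot\rho+H_r(c)|\leq\omega$ and $|\dot x|\leq2|r(c)|^{1/2}+\omega$ almost everywhere;
\item[2)] on each interval where $\mathrm{dist}(c,\mathcal Z_0)>\omega$, the curve is the projection of a broken trajectory in $S\setminus\mathcal Z$;
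\item[3)] either $T'=T$ or $c(T')\in\mathcal Z_0$.
\end{itemize}
The curve with $T'=0$ is one of these. Since $\mathcal Z_0$ is closed, Zorn's lemma gives such a curve which is maximal for extension. We claim that it has $T'=T$.

Otherwise, Lemma \ref{step} allows us to append a short segment which satisfies 1), stays within distance $\omega$ of $c(T')$, and ends at $\pi(m)$ for some $m\in S$. If $m\notin\mathcal Z$, we continue along the broken trajectory of $m$, until the time $T$ or until it ceases to exist. In the latter case it leaves every compact subset of $\Sigma_b\setminus\mathcal Z$, so its projection converges to a point of $\mathcal Z_0$. In all cases we contradict the maximality.

By the Arzel\`a--Ascoli theorem, these curves converge uniformly on $[0,T]$ along a sequence $\omega\to0$. The limit $c$ satisfies
\begin{equation}\label{incl}
\dot\rho=-H_r(c),\qquad|\dot x|\leq2|r(c)|^{1/2}\qquad\text{almost everywhere.}
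\end{equation}
On each component of $\{t;\,c(t)\notin\mathcal Z_0\}$, it is the projection of a broken trajectory in $S\setminus\mathcal Z$. To see this, use 2), make the lifts converge at one time of the component, and use the continuity of the broken flow. At the remaining times we lift $c$ by setting $\xi=0$. The lifted curve lies in $S$, and it is continuous because $\xi^2=r(c)$. Property (iii) of rays follows from (\ref{incl}). If $s\geq3$, the diffractive points lie outside $\mathcal Z$, so the ray is a generalized bicharacteristic.

We have thus found a ray of the required kind through every point of $S$. Suppose that such a ray has a limit point in $\Sigma_b\setminus\mathcal F$ at a finite end of its interval. By (\ref{incl}), or by the Hamilton equations in the interior, it converges to that point, which belongs to $S$. It can then be continued in $S$ by the local result. Taking maximal extensions, we obtain Theorem \ref{thm2}.

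\medskip\noindent
{\it Remark}. In \cite[Definition 24.3.7]{Ho} it is also required that $\dot\xi=0$ at non-diffractive glancing points. This holds automatically. Every ray satisfies (\ref{incl}). Suppose that it meets such a point at $t=0$, and let $M=\max_{|t|\leq\sigma}x(t)$. We have $\frac{d}{dt}r_0(\rho)=\Oo(x)$ and $r-r_0\leq C|t|x$ along the ray, so $\xi^2\leq C\sigma M$ for $|t|\leq\sigma$. Then $M\leq2\sigma(C\sigma M)^{1/2}$, which gives $M=\Oo(\sigma^3)$ and $\xi=\Oo(t^2)$.

\section{Scattering by non-trapping obstacles}\label{scat}

In this section $s\geq3$, and $(x,\xi)$ denotes a point of $T^*\R^n$. We consider frequencies
\begin{equation}\label{lambda}
\Re\lambda=1/h,\qquad\Im\lambda=o(h^{-1/s}).
\end{equation}
We lift generalized geodesics to $T^*\Omega$ by setting $\xi=dx/dt$.

\begin{lemma}\label{helm}
Let $v$ be moderate in $H^2_{\rm loc}(\overline\Omega)$ and satisfy the boundary condition, and let $(\Delta+\lambda^2)v$ be negligible in $L^2_{\rm loc}(\overline\Omega)$. Suppose that $v$ is not negligible in $L^2$ on any neighborhood of $x_0\in\overline\Omega$. Then $x_0$ lies on a generalized geodesic, defined for all times, whose points in $T^*\Omega$ are singular for $v$.
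\end{lemma}

\begin{proof}
We first show that $v$ has a singular point above $x_0$, possibly in the zero section. Use local coordinates $z$ centered at $x_0$, normal ones if $x_0\in\partial\Omega$. Let $y$ denote the tangential variables in that case, and all the variables otherwise. Let $w=\phi e^{-L\tau|z|^2}$, where $\phi\in\Gs_0$ is real and equal to $1$ near $0$, and $L|z|^2\geq2$ on $\supp\nabla\phi$. Green's formula gives
$$
\|h\nabla(wv)\|^2=\Re(-h^2\Delta v|w^2v)+\|h(\nabla w)v\|^2.
$$
Hence $\|hD_y(wv)\|\leq a\|wv\|+\Oo(e^{-\tau})$, where $a$ depends only on the chart. If all points above $x_0$ were regular, the proofs of (\ref{lowfreq}) and (\ref{gauss}), in the variables $y$, would give $wv=\Oo(e^{-\tau})$ when $\supp\phi$ is small. Then $v$ would be negligible near $x_0$.

Now put $u=e^{-i\lambda t}v$. By (\ref{lambda}), $u$ is admissible on $\R\times\overline\Omega$, and $(\partial_t^2-\Delta)u$ is locally negligible, so $\mathcal F=\emptyset$. Let $0\neq\phi\in\Gs_0(\R)$, and let $\beta\in\Gs_0(\R)$ be equal to $1$ near $-1$. The Paley--Wiener estimate $|\widehat\phi(\sigma)|\leq C\exp(C|\Im\sigma|-c|\sigma|^{1/s})$ shows that $(1-\beta(hD_t))\phi e^{-i\lambda t}$ is negligible. So the norm of $\beta(hD_t)\phi e^{-i\lambda t}$ and its reciprocal are both moderate. Testing with product cutoffs, we see that $u$ is singular at $(t,-1;m)$ exactly when $v$ is singular at $m$.

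Theorem \ref{thm2} now provides the geodesic. It exists for all times, since the variable dual to $t$ is conserved and the speed is finite.
\end{proof}

\medskip\noindent
We next express the outgoing condition microlocally. Let the open ball $B_R$, centered at $0$, contain the obstacle. Let $v=R(\lambda)f$, where $f$ is supported in $B_R$, and assume that $f$ and $v$ are moderate in $L^2(\Omega\cap B_{R+3})$. Take $\chi_0\in C_0^\infty(B_{R+2})$ equal to $1$ near $\overline{B_{R+1}}$. With $R_0(\lambda)$ the free outgoing resolvent, we have
$$
(1-\chi_0)v=R_0(\lambda)[\Delta,\chi_0]v.
$$
This holds for $\Im\lambda>0$, and then by analytic continuation. By elliptic regularity, $[\Delta,\chi_0]v$ is moderate in $L^2$.

Off the diagonal, the asymptotics of the Hankel functions show that the kernel of $R_0(\lambda)$ equals $e^{i|x-x'|/h}k(x,x';h)$. Locally, $k$ is holomorphic and moderate in a fixed complex neighborhood. Together with elliptic regularity, this shows that $v$ is moderate in $H^2_{\rm loc}(\overline\Omega)$. If $|x'|<|x|$ and $x\cdot\xi\leq0$, then $(x-x')/|x-x'|\neq\xi$. By (G3), we conclude that
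\begin{equation}\label{outgoing}
v\text{ is regular at }(x,\xi)\quad\text{if }|x|>R+3,\ x\cdot\xi\leq0.
\end{equation}
On the other hand, the non-trapping condition makes the backward half of every generalized geodesic unbounded. Each generalized geodesic therefore meets the region in (\ref{outgoing}), and is a straight line at all earlier times.

\bigskip\noindent
{\it Proof of Theorem \ref{thm3}}(a). Let $B_R$ also contain $\supp\chi$. We claim that for some $c>0$,
\begin{equation}\label{rough}
\|R(\lambda)\|_{L^2(\Omega\cap B_R)\to L^2(\Omega\cap B_{R+3})}\leq\exp\big((\Re\lambda)^{1/s}\big)
\end{equation}
whenever $\Re\lambda>1/c$, $|\Im\lambda|<c(\Re\lambda)^{1/s}$, and $\lambda$ is not a pole. Otherwise there are a sequence $\lambda$ as in (\ref{lambda}) and functions $v=R(\lambda)f$, with $f$ supported in $B_R$,
$$
\|v\|_{L^2(\Omega\cap B_{R+3})}=1,\qquad\|f\|\leq\exp(-h^{-1/s}).
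$$
By compactness, there is a point near which $v$ is not negligible. Lemma \ref{helm} then contradicts (\ref{outgoing}). This proves the claim. The norm in (\ref{rough}) is unbounded near each resonance, so the region contains none.

To improve the bound, we use the non-trapping estimate on the real axis, $\|\chi R(\lambda)\chi\|\leq C/\lambda$ for $\lambda\geq1$. It follows from \cite{MS} by Vainberg's method, see \cite[Section 4.6]{DZ}. For large $k$, put $w=ck^{1/s}/2$ and $T=6/c$, and consider
$$
k\,e^{-iT\lambda}e^{-(\lambda-k)^2/w^2}\chi R(\lambda)\chi,\qquad|\Re\lambda-k|\leq k/2,\quad-w\leq\Im\lambda\leq0.
$$
This holomorphic function is $\Oo(1)$ on the upper side of the rectangle, by the non-trapping estimate. It is $\Oo(1)$ on the lower side by (\ref{rough}), since $Tw=3k^{1/s}$. It is $\Oo(1)$ on the vertical sides because $k^2/w^2\gg k^{1/s}$. The maximum principle bounds it on the segment $\Re\lambda=k$, which gives (a) with $c/2$ in place of $c$.\hfill$\Box$

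\bigskip\noindent
{\it Proof of Theorem \ref{thm3}}(b). Let $h=1/k$, and let $\chi\in C_0^\infty(B_R)$ be equal to $1$ near the obstacle. The total field is
$$
v=(1-\chi)e^{ikx\cdot\omega}-R(k)[\Delta,\chi]e^{ikx\cdot\omega}.
$$
By the non-trapping estimate, it is locally polynomially bounded in $k$. Applying (\ref{outgoing}) to the second term, we see that the singular points of $v$ with $|x|>R+3$, $x\cdot\xi\leq0$ all have $\xi=\omega$. Any geodesic provided by Lemma \ref{helm} therefore arrives from infinity with direction $\omega$. By assumption none of these passes through $x_0$, so $v$ is negligible in $L^2$ near $x_0$. Local elliptic estimates lose only powers of $k$, and give the pointwise bound.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{BLR} C. Bardos, G. Lebeau, and J. Rauch, {\it Scattering frequencies and Gevrey 3 singularities}, Invent. Math. {\bf 90} (1987), 77--114.

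\bibitem{CL} B. Colmey and R. Lascar, {\it Partial differential operators and Fourier integral operators in the Gevrey setting and applications}, arXiv:2503.04189.

\bibitem{DZ} S. Dyatlov and M. Zworski, {\it Mathematical theory of scattering resonances}, Amer. Math. Soc., 2019.

\bibitem{HL} T. Harg\'e and G. Lebeau, {\it Diffraction par un convexe}, Invent. Math. {\bf 118} (1994), 161--196.

\bibitem{HLSZ1} M. Hitrik, R. Lascar, J. Sj\"ostrand, and M. Zerzeri, {\it Semiclassical Gevrey operators in the complex domain}, arXiv:2009.09125.

\bibitem{HLSZ2} M. Hitrik, R. Lascar, J. Sj\"ostrand, and M. Zerzeri, {\it Semiclassical Gevrey operators and magnetic translations}, arXiv:2009.09128.

\bibitem{Ho} L. H\"ormander, {\it The analysis of linear partial differential operators I, III}, Springer, 1983, 1985.

\bibitem{Ko} H. Komatsu, {\it The implicit function theorem for ultradifferentiable mappings}, Proc. Japan Acad. Ser. A {\bf 55} (1979), 69--72; {\it Ultradifferentiability of solutions of ordinary differential equations}, ibid. {\bf 56} (1980), 137--142.

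\bibitem{La} B. Lascar, {\it Propagation des singularit\'es Gevrey pour des op\'erateurs hyperboliques}, Amer. J. Math. {\bf 110} (1988), 413--449.

\bibitem{LL91} B. Lascar and R. Lascar, {\it Propagation des singularit\'es Gevrey pour la diffraction}, Comm. Partial Differential Equations {\bf 16} (1991), 547--584.

\bibitem{LL97} B. Lascar and R. Lascar, {\it FBI transforms in Gevrey classes}, J. Anal. Math. {\bf 72} (1997), 105--125.

\bibitem{Le} G. Lebeau, {\it R\'egularit\'e Gevrey 3 pour la diffraction}, Comm. Partial Differential Equations {\bf 9} (1984), 1437--1494.

\bibitem{MS} R. Melrose and J. Sj\"ostrand, {\it Singularities of boundary value problems I, II}, Comm. Pure Appl. Math. {\bf 31} (1978), 593--617; {\bf 35} (1982), 129--168.

\bibitem{Ro} M. Rouleux, {\it Absence of resonances for semiclassical Schr\"odinger operators with Gevrey coefficients}, Hokkaido Math. J. {\bf 30} (2001), 475--517.

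\bibitem{Sj80} J. Sj\"ostrand, {\it Propagation of analytic singularities for second order Dirichlet problems}, Comm. Partial Differential Equations {\bf 5} (1980), 41--94.

\bibitem{Sj82} J. Sj\"ostrand, {\it Singularit\'es analytiques microlocales}, Ast\'erisque {\bf 95} (1982).

\bibitem{SZ95} J. Sj\"ostrand and M. Zworski, {\it The complex scaling method for scattering by strictly convex obstacles}, Ark. Mat. {\bf 33} (1995), 135--172.

\bibitem{SZ07} J. Sj\"ostrand and M. Zworski, {\it Fractal upper bounds on the density of semiclassical resonances}, Duke Math. J. {\bf 137} (2007), 381--459.

\bibitem{Xi} H. Xiong, {\it Boundary spectral estimates for semiclassical Gevrey operators}, arXiv:2408.09098.

\bibitem{Zw} M. Zworski, {\it Semiclassical analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
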